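# Graph Canonisation is Quasipolynomial in the Eigenvalue Multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multiplicities of the eigenvalues of a graph restrict its symmetries. Babai, Grigoryev, and Mount (1982) turned this observation into an isomorphism test running in time $n^{O(m)}$ on $n$-vertex graphs whose eigenvalues have multiplicity at most $m$. Evdokimov and Ponomarenko (1999) reduced the time to $f(m)\,n^{O(1)}$ for a function $f$ that is at least exponential. We show that a canonical form and the automorphism group can be computed deterministically in time
$$2^{(\log m)^{O(1)}}\,n^{O(1)}.$$
The multiplicities may be those of any matrix determined by the 2-dimensional Weisfeiler–Leman algorithm, such as the adjacency, Laplacian, or distance matrix. In particular, isomorphism is decidable in polynomial time up to multiplicity $2^{(\log n)^{\varepsilon}}$, for some absolute constant $\varepsilon>0$.

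The main tool is an extension of Babai's quasipolynomial algorithm from strings to linear representations. A vector can be canonised under a permutation group acting linearly in time polynomial in the dimension and quasipolynomial in the largest degree of an irreducible constituent.

## 1 Introduction

Spectra and the Weisfeiler–Leman algorithm ($k$-WL) are two classical sources of graph invariants, and neither determines a graph. Rattan and Seppelt [20] showed that the eigenvalues and eigenprojections of all commonly used graph matrices carry strictly less information than 2-WL. No fixed dimension $k$ decides isomorphism [6]. Hordan, Dym, and Seppelt [14] recently proved that this failure persists for multigraphs all of whose eigenvalues are simple; see also [18].

The spectrum can nevertheless help in a different way. Automorphisms preserve eigenspaces, so small eigenspaces should make isomorphism testing easy. How much does a bound $m$ on the eigenvalue multiplicities help? The question also arises in graph learning, where spectral features are defined only up to a change of basis in each eigenspace [14, 17].

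Eigenvalue multiplicity is one of the oldest parameters in the study of graph isomorphism. Babai, Grigoryev, and Mount [3] gave an algorithm with running time $n^{O(m)}$, and Fürer [10] gave one that avoids numerical computation. Evdokimov and Ponomarenko [9] removed $m$ from the exponent of $n$. To our knowledge, theirs is the best bound so far. It is polynomial only when $m$ is at most logarithmic in $n$.

Babai's quasipolynomial algorithm [1, 2] suggests that much more should be possible. It has been refined to time $n^{(\log k)^{O(1)}}$, where $k$ is the maximum degree [11], the genus [19], the treewidth [26], or the Hadwiger number [12]. These bounds are polynomial only for constant $k$. For eigenvalue multiplicity, we obtain a bound that is both quasipolynomial in the parameter and polynomial in the size of the graph.

### 1.1 Our Results: Graphs of small multiplicity

Graphs may be directed and may have vertex and edge colours from an ordered set. The *adjacency algebra* $\mathcal W$ of a graph $G$ on $V$ is spanned by the indicator matrices of the stable 2-WL colour classes. The following parameter comes from the theory of coherent configurations, cf. [7, 9].

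**Definition 1.1.** The *multiplicity* $\mu(G)$ is the largest number of times that an irreducible module of $\mathcal W\otimes\mathbb C$ occurs in $\mathbb C^V$.

**Theorem 1.2.** *There is a deterministic algorithm which, given an $n$-vertex graph $G$, computes a canonical labelling of $G$ and generators of $\operatorname{Aut}(G)$ in time $2^{(\log\mu(G))^{O(1)}}n^{O(1)}$.*

Every matrix in $\mathcal W\otimes\mathbb C$ has an eigenvector in every irreducible module, and therefore an eigenspace of dimension at least $\mu(G)$. The adjacency algebra contains the adjacency, Laplacian, signless Laplacian, Seidel, and distance matrices. It also contains the values of all equitable matrix maps of [20]. This yields the following.

**Corollary 1.3.** *Graphs for which one of these matrices has only eigenspaces of dimension at most $m$ can be canonised, and tested for isomorphism, in time $2^{(\log m)^{O(1)}}n^{O(1)}$. For some absolute constant $\varepsilon>0$, this is polynomial whenever $m\le 2^{(\log n)^\varepsilon}$.*

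Since $\mu(G)\le n$, Theorem 1.2 contains Babai's bound, which we use as a black box. For the same reason, a polynomial dependence on $\mu(G)$ would place graph isomorphism in $\mathsf P$.

Small multiplicity does not force small colour classes, even after individualising many vertices. For an example, let $w$ be even and $m=w^2$. Let $\mathbb Z_2\wr\mathbb Z_m$ act on the pairs consisting of an interval of length $w$ in $\mathbb Z_m$ and a 0/1-assignment to it. Colour pairs of points by their orbits. The group has an abelian normal subgroup of index $m$, so $\mu\le m$. Fixing $w/2$ points freezes at most half of the $m$ coordinates. Their stabiliser therefore still has an orbit of size at least $2^{w/2}$.

### 1.2 Our Results: Babai's theorem for linear actions

The *width* of a representation of a finite group is the largest degree of its irreducible constituents over an algebraically closed field. To *canonise* an element $y$ under a group $\Gamma$ means to compute two things:

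- a representative $y^*$ of the orbit $\Gamma y$ which does not depend on the choice of $y$ in this orbit;
- the coset $\{g\in\Gamma \mid gy=y^*\}$.

**Theorem 1.4.** *Let $\Gamma\le\operatorname{Sym}(n)$ be given by generators, and let a representation $\rho\colon\Gamma\to\operatorname{GL}_D(\mathbb Q)$ of width at most $m$ be given by their images. Suppose that integers $b$ and $1\le\delta\le2^b$ are given such that all $\delta\rho(g)$, $g\in\Gamma$, are integer matrices with entries of absolute value at most $2^b$.*

*Then every $u\in\mathbb Z^D$ with entries of absolute value at most $2^b$ can be canonised deterministically in time $2^{(\log m)^{O(1)}}(n+D+b)^{O(1)}$. The representative depends only on $\Gamma,\rho,\delta,b$, and the orbit of $u$.*

For permutation matrices and $m=n$, this is Babai's theorem on strings. The proof of Theorem 1.2 has four steps, of which the first two establish Theorem 1.4.

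1. **Find a short orbit of lines.** A finite linear group of degree $m$ has a line with at most $2^{O(\log^3m)}$ images. The case analysis is Clifford theory of the kind used to prove Jordan's theorem, cf. [8]. It relies on the classification of finite simple groups.

2. **Canonise under monomial groups.** Evaluating a vector on such an orbit gives a short string whose entries are permuted and multiplied by roots of unity. We treat small prime orders by Babai's algorithm and large ones by linear algebra.

3. **Carry a group through colour refinement.** We follow the vectors obtained from words in the adjacency matrices and colour indicators. Such words underlie equivalence testing for weighted automata [25] and the Specht–Wiegmann theorems of [13, 20]. Here a group permutes the letters. Canonising Gram matrices makes this group commute with $\mathcal W$, which keeps the width at most $\mu$ throughout.

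4. **Split small colour classes.** Alternating between colour refinement and splitting small classes is an idea of Ponomarenko, developed in [12, 19]. There may be many small classes, and splitting all of them at once would produce a group of large width. We use central idempotents to select a canonical family of at most $\mu$ refinements.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, $\mathbf 1$ for the all-ones vector, $\mathbf 1_C$ for an indicator vector, and $\odot$ for the entrywise product. In asymptotic bounds, $\log m$ stands for $\max\{2,\log_2m\}$.

### 2.1 Adjacency Algebras

We recall standard facts, cf. [7]. On input $G$, 2-WL computes in polynomial time a canonically ordered partition of $V\times V$. Let $A_1,\dots,A_r$ be the 0/1-matrices of its classes. Their rational span $\mathcal W$ is an algebra closed under transposition, and is thus semisimple. Every edge colour of $G$ is a union of classes, and $\operatorname{Aut}(G)$ consists of the permutations that preserve every $A_i$.

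The diagonal matrices among the $A_i$ sum to the identity. Their supports are the *fibres*. Every $A_i$ is supported on a product of two fibres. If it is supported on $\Delta\times\Delta$, then all its rows and columns indexed by $\Delta$ have the same sum, its *valency*.

### 2.2 Width

We only consider representations in characteristic zero or in characteristic not dividing the group order. Width does not increase under passing to subgroups, subrepresentations, or duals. The width of a direct sum is the maximum of the widths, and that of a tensor product is at most their product. Reduction modulo a prime not dividing the group order preserves the width [24, §15.5].

**Lemma 2.1.** *Let $U$ be a $\mathcal W$-submodule of $(\mathbb Q^V)^d$. If a finite group acts linearly on $U$ and commutes with $\mathcal W$, then this representation has width at most $d\mu(G)$.*

*Proof.* Write $U\otimes\mathbb C=\bigoplus_S S\otimes M_S$, where $S$ ranges over the irreducible modules of $\mathcal W\otimes\mathbb C$. Then $\dim M_S\le d\mu(G)$. By Schur's lemma, the group acts only on the factors $M_S$. ∎

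### 2.3 Permutation Groups and Canonisation

Groups are stored by generators, and cosets by a group and a representative. We use the following deterministic algorithms.

- For permutation groups, one can in polynomial time test membership, evaluate a homomorphism given on generators, and compute kernels, preimages, and point stabilisers of explicitly given actions [23]. Evaluation uses straight-line programs of polynomial length.
- One can in polynomial time compute chief and composition series, recognise the alternating composition factors, and find their natural actions; see Kantor [15], Kantor and Luks [16a], and [23, Chapter 3].
- Over a finite field, one can factor polynomials [5] and decompose semisimple algebras and modules [21], in time polynomial in the input size and the characteristic.

A group $\Gamma\le\operatorname{Sym}(n)$ has a polynomial-time computable generating set that depends only on $\Gamma$. For all $i,j$, take the lexicographically least element that fixes $1,\dots,i-1$ and maps $i$ to $j$, if there is one. We always switch to these generators. Thus every choice made by a deterministic algorithm depends on the group and not on how it was given.

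**Theorem 2.2** (Babai [1, 2]). *A string of length $s$ over an ordered alphabet can be canonised under a given subgroup of $\operatorname{Sym}(s)$ in time $2^{(\log s)^{O(1)}}$ times a polynomial in the input size.*

By taking preimages, this also applies to a group $\Gamma\le\operatorname{Sym}(n)$ with a given action on $[s]$.

As in [4], canonisations can be composed. Let $\varphi\colon Y\to Y'$ be equivariant. To canonise $y\in Y$, first canonise $\varphi(y)$. This gives a representative $y'$ and a coset $\Gamma'g$, where $\Gamma'$ is the stabiliser of $y'$. Then canonise $gy$ under $\Gamma'$. This is valid because $\Gamma'$ and $\Gamma'gy=\Gamma y\cap\varphi^{-1}(y')$ depend only on $\Gamma y$.

In particular, a tuple can be canonised one coordinate at a time. If $\varphi$ is injective on the orbit of $y$, then it suffices to canonise $\varphi(y)$.

## 3 Canonising Vectors

This section proves Theorem 1.4. Throughout, $\Gamma\le\operatorname{Sym}(n)$, and $F$ is a finite field of odd characteristic $\ell>n$. Thus $\ell$ does not divide $|\Gamma|$. Factors polynomial in $n$, $\ell$, and $\log|F|$ are suppressed in the running times of Sections 3.1 and 3.2.

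### 3.1 Short Orbits of Lines

We use one consequence of the classification of finite simple groups.

**Fact 3.1.** *Let $T$ be a non-abelian simple group which is not alternating. If $T$ has a faithful projective representation of degree $m$ in characteristic not dividing $|T|$, then $|T|\le2^{O(\log^2m)}$.*

Indeed, there are finitely many sporadic groups. A group of Lie type of rank $k$ over $\mathbb F_q$ has order $q^{O(k^2)}$, while $m\ge q^{\Omega(k)}$ by Landazuri and Seitz [16b].

**Lemma 3.2.** *Let $\rho\colon\Gamma\to\operatorname{GL}_m(F)$ be a representation whose image does not consist of scalars. In time $m^{O(1)}$, one can compute an extension $F'/F$ of degree at most $m$ and a subspace $0\ne E\le F'^m$ such that $\dim E\le m/2$ and the $\Gamma$-orbit of $E$ has size $2^{O(\log^2m)}$.*

*Proof.* Compute a chief series of $\Gamma$. Let $N$ be its smallest term with non-scalar image, and let $K$ be the preceding term. Then $\rho(K)$ consists of scalars, and no normal subgroup of $\Gamma$ lies strictly between $K$ and $N$. Hence $K$ is exactly the set of elements of $N$ with scalar image. Distinguish three cases.

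*Case 1: $\rho(N)$ is abelian.* Over the algebraic closure, $\rho(N)$ has at least two and at most $m$ common eigenspaces. They are permuted by $\Gamma$. Let $E$ be one of least dimension. The algebra $F[\rho(N)]$ is a product of fields of total degree at most $m$, and $E$ is defined over one of these fields. It is found by decomposing this algebra.

In the other two cases, we find $g\in N\setminus K$ such that $gK$ has at most $2^{O(\log^2m)}$ conjugates under $\Gamma$. This suffices. The matrix $\rho(g)$ is semisimple and non-scalar, so it has an eigenspace $E$ of dimension at most $m/2$ over an extension of degree at most $m$. The set of eigenspaces of $\rho(g)$ depends only on $gK$. Hence the orbit of $E$ has size at most $m\cdot2^{O(\log^2m)}$.

*Case 2: $N/K$ is abelian and $\rho(N)$ is not.* The elements of $N$ whose images are central in $\rho(N)$ form a normal subgroup of $\Gamma$. It contains $K$ and differs from $N$, so it equals $K$. For $g,h\in N$, we have
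$$\rho(h)\rho(g)\rho(h)^{-1}=\chi_g(h)\rho(g)$$
with a scalar $\chi_g(h)$. If $\chi_g=\chi_{g'}$, then $\rho(g^{-1}g')$ is central in $\rho(N)$, so $gK=g'K$. Thus representatives of distinct cosets of $K$ give eigenvectors with distinct characters for the conjugation action of $N$ on $m\times m$ matrices. They are linearly independent, whence $|N/K|\le m^2$. Any $g\in N\setminus K$ will do.

*Case 3: $N/K\cong T^t$ for a non-abelian simple group $T$.* The group $N/K$ embeds in $\operatorname{PGL}_m(F)$, and hence in $\operatorname{GL}_{m^2}(F)$. An elementary abelian 2-subgroup of the latter is diagonalisable, so it has rank at most $m^2$. As $|T|$ is even, $t\le m^2$. Likewise, if $T\cong\operatorname{Alt}(k)$, then $\lfloor k/4\rfloor\le m^2$.

Choose $gK$ in one of the factors $T$. If $T\cong\operatorname{Alt}(k)$ with $k\ge7$, take a 3-cycle. It has at most $tk^3=m^{O(1)}$ conjugates, since $\operatorname{Aut}(T)=\operatorname{Sym}(k)$. Otherwise take any non-identity element. It has at most $t|T|\le2^{O(\log^2m)}$ conjugates by Fact 3.1. ∎

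**Corollary 3.3.** *Given $\rho\colon\Gamma\to\operatorname{GL}_m(F)$, one can compute in time $2^{O(\log^3m)}$ an extension $F'/F$ of degree at most $m^{\log m}$ and a line in $F'^m$ whose $\Gamma$-orbit has size $2^{O(\log^3m)}$.*

*Proof.* If the image consists of scalars, take any line. Otherwise apply Lemma 3.2, enumerate the orbit of $E$, and compute the stabiliser of $E$. Continue with the action of this stabiliser on $E$. The dimension at least halves in each step, so there are at most $\log m$ steps. Both the field degrees and the subgroup indices multiply. ∎

### 3.2 Monomial Actions

**Lemma 3.4.** *Let $p\le n$ be prime. Suppose that $\Gamma$ acts on $[s]$, and on $\mathbb F_p^s$ by maps of the form*
$$(g\alpha)_{g(i)}=\alpha_i+c(g,i).$$
*Then $\alpha\in\mathbb F_p^s$ can be canonised in time $2^{(\log s)^{O(1)}}$.*

*Proof.* The group acts on $[s]\times\mathbb F_p$, and $\alpha$ can be regarded as a subset of this set. If $p\le s$, apply Theorem 2.2 to its indicator string, which has length at most $s^2$.

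Let $p>s$. Let $N$ be the kernel of the action on $[s]$. It acts on $\mathbb F_p^s$ by translations, which form a subspace $T$. Since $N$ is normal, $T$ is invariant under the coordinate permutations induced by $\Gamma$.

The order of $\Gamma/N\le\operatorname{Sym}(s)$ is coprime to $p$. By averaging, there exist

- a vector $o$ with $go\equiv o\pmod T$ for all $g\in\Gamma$, and
- a linear projection $\pi$ of $\mathbb F_p^s$ with kernel $T$ that commutes with these coordinate permutations.

Both can be found by solving linear equations, independently of $\alpha$. The map $\alpha\mapsto\pi(\alpha-o)$ is equivariant if $\Gamma$ acts on its values just by permuting coordinates.

Canonise the string $\pi(\alpha-o)$ by Theorem 2.2. This gives a representative $\sigma$ and a coset $\Gamma'g$, with $N\le\Gamma'$. Set $\alpha^*=o+\sigma$. Then $g\alpha\in\alpha^*+T$, so linear algebra yields an element of $N$ mapping $g\alpha$ to $\alpha^*$.

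It remains to find the stabiliser of $\alpha^*$, which lies in $\Gamma'$. For each generator $h$ of $\Gamma'$, choose $\nu_h\in N$ such that $\nu_hh$ fixes $\alpha^*$. Let $H$ be generated by these products and by the kernel $N_0$ of the action on $[s]\times\mathbb F_p$. Then $H$ fixes $\alpha^*$, and $HN=\Gamma'$. The stabiliser of $\alpha^*$ in $N$ is $N_0\le H$. Hence $H$ is the full stabiliser. ∎

**Lemma 3.5.** *Suppose that $\Gamma$ acts on $[s]$, and on $F^s$ by maps of the form*
$$(ga)_{g(i)}=c(g,i)\,a_i,\qquad c(g,i)^{n!}=1.$$
*Then $a\in F^s$ can be canonised in time $2^{(\log s)^{O(1)}}$.*

*Proof.* Write $e=\gcd(n!,|F|-1)$ as a product $p_1\cdots p_k$ of primes, with repetitions. Then $p_j\le n$ and $k\le\log|F|$. For $0\le j\le k$, let $a^{(j)}$ be obtained by raising every entry of $a$ to the power $e/(p_1\cdots p_j)$. The group acts monomially on each of these vectors, and the maps $a^{(j)}\mapsto a^{(j-1)}$ are equivariant. We canonise $a^{(0)},\dots,a^{(k)}=a$ in this order.

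On $a^{(0)}$, the group only permutes coordinates, because $c(g,i)^e=1$. So Theorem 2.2 applies.

Suppose that $y=a^{(j-1)}$ has been canonised, and replace $\Gamma$ by its stabiliser. Put $p=p_j$. If $y_i=0$, then $a^{(j)}_i=0$. The remaining coordinates form an invariant set. For each of them, $a_i^{(j)}$ is one of the $p$ roots of $X^p-y_i$ in $F$.

Let $\zeta_i$ be the least such root in a fixed order on $F$, and fix a primitive $p$-th root of unity $\omega$. Write $a_i^{(j)}=\zeta_i\omega^{\alpha_i}$. The group acts on $\alpha$ as in Lemma 3.4, which canonises it. ∎

### 3.3 Proof of Theorem 1.4

Take the first $2b+D+2$ odd primes that exceed $n$ and do not divide $\delta$. They are polynomially bounded, and their product exceeds $2D4^b$. Every vector $\delta\rho(g)u$ is integral with entries of absolute value at most $D4^b$. Hence reduction modulo all these primes is injective on the orbit of $u$.

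For each of these primes $\ell$, decompose $\mathbb F_\ell^D$ into irreducible $\Gamma$-submodules. Let $M$ be one of them. Its endomorphism ring is a finite field $F$ of degree at most $D$ over $\mathbb F_\ell$. As an $F\Gamma$-module, $M$ is absolutely irreducible of dimension at most $m$.

Apply Corollary 3.3 to the dual of $M$ over $F$. We obtain an extension $F'$ and an orbit of $s\le2^{O(\log^3m)}$ lines in $M^*\otimes_F F'$. Choose a non-zero functional $\varphi_1$ on the first line. For every $i$, choose $t_i\in\Gamma$ mapping the first line to the $i$-th, and put $\varphi_i=t_i\varphi_1$. Then
$$g\varphi_i=c(g,i)\,\varphi_{g(i)},$$
where $c(g,i)$ is an eigenvalue of $t_{g(i)}^{-1}gt_i$. In particular, $c(g,i)^{n!}=1$.

By absolute irreducibility, the $\varphi_i$ span $M^*\otimes_FF'$. Thus the map $x\mapsto(\varphi_i(x))_{i\in[s]}$ is injective on $M$. It is equivariant for the monomial action with multipliers $c(g,i)^{-1}$.

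We have mapped the orbit of $u$ injectively and equivariantly into a product of polynomially many monomial representations. The construction depends only on $\Gamma,\rho,\delta,b$. Canonise the factors one after another, applying Lemma 3.5 to the current subgroup. Each field has degree at most $Dm^{\log m}$ over its prime field, and $\log s=O(\log^3m)$. The time bound follows. ∎

## 4 Canonising Graphs

Fix a graph $G$ on $V$, with $n=|V|$, matrices $A_1,\dots,A_r$, adjacency algebra $\mathcal W$, and multiplicity $\mu$. A procedure is *canonical* if every isomorphism between two inputs maps the first output to the second. Labels and colour indices are ordered objects, which isomorphisms leave fixed. A procedure is *fast* if it runs in time $2^{(\log\mu)^{O(1)}}n^{O(1)}$.

### 4.1 Equitable Partitions and Charts

For a partition $\mathcal P$ of $V$, let $\mathbb Q^{\mathcal P}\le\mathbb Q^V$ be the space of vectors that are constant on its classes. We call $\mathcal P$ *equitable* if $\mathbb Q^{\mathcal P}$ is $\mathcal W$-invariant.

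For a set $\mathcal F$ of vectors, $\langle\mathcal F\rangle$ denotes the coarsest equitable partition on whose classes all these vectors are constant. It is computed by colour refinement. Start with the partition $\mathcal R$ into common level sets of $\mathcal F$, and repeatedly replace $\mathcal R$ by the common level sets of the vectors $A_i\mathbf 1_R$, $R\in\mathcal R$. Inside angle brackets, a partition stands for the indicator vectors of its classes.

We use the formalism of labelling cosets [4, 22]. A *labelling* of a set $K$ is a bijection $\lambda\colon K\to[|K|]$. A *labelling coset* is a set $\Lambda=\Gamma\lambda$ with $\Gamma\le\operatorname{Sym}(|K|)$. Its *width* is that of the permutation representation of $\Gamma$.

A labelling of an equitable partition $\mathcal P$ orders the basis $(\mathbf 1_C)_{C\in\mathcal P}$ of $\mathbb Q^{\mathcal P}$. The matrices of $A_1,\dots,A_r$ in this ordered basis are its *quotient matrices*.

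**Definition 4.1.** A *chart* of an equitable partition is a labelling coset all of whose members give the same quotient matrices.

By Lemma 2.1, every chart has width at most $\mu$. Our aim is to compute canonically a chart of the partition into singletons.

**Lemma 4.2.** *The following tasks have fast canonical procedures.*

1. *(Merging.) Given a non-empty family of polynomially many charts of $\mathcal P$, compute one chart of $\mathcal P$.*
2. *(Coarsening.) Given a chart of $\mathcal P$ and a coarser equitable partition $\mathcal Q$, compute a chart of $\mathcal Q$.*

*Proof.* For (1), keep the charts with lexicographically least quotient matrices, and return the smallest labelling coset containing their union. Its group is generated by permutations that fix these matrices. Hence it is a chart.

For (2), regard $\mathcal Q$ as an equivalence relation on $\mathcal P$. Each labelling in the chart turns it into a 0/1-matrix. The group of the chart acts on such matrices with width at most $\mu^2$. Use Theorem 1.4 to keep only the labellings that produce the canonical matrix.

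Each remaining labelling induces a labelling of $\mathcal Q$, by ordering its classes according to their least labels. The induced labellings form a coset. Their quotient matrices are determined by those of $\mathcal P$ and by the canonical matrix, so they form a chart. ∎

### 4.2 Closure under Colour Refinement

The next lemma converts a labelling coset on a family of vectors into a chart. Whatever the width of the input, the output has width at most $\mu$. This allows us to apply it polynomially many times in succession.

**Lemma 4.3.** *Let $(f_k)_{k\in K}$ be a family of vectors in $\{0,\dots,n\}^V$, and let $\Lambda$ be a labelling coset of $K$ of width at most $d$. A chart of $\langle f_k\mid k\in K\rangle$ can be computed canonically in time $2^{(\log d\mu)^{O(1)}}(n+|K|)^{O(1)}$.*

*Proof.* Let $\mathcal R$ be the partition of $V$ into common level sets of the $f_k$. It suffices to prove the following.

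**Claim.** Within this time bound, one can canonically compute a labelling coset of $\mathcal R$ which has width at most $\mu$ and is a chart if $\mathcal R$ is equitable.

Indeed, if $\mathcal R$ is not equitable, apply the claim again to the family $A_i\mathbf 1_R$, indexed by $\mathcal R\times[r]$. Label this set lexicographically, using the labellings of $\mathcal R$ just obtained. The resulting permutation representation is a sum of $r$ copies of the previous one, so it has width at most $\mu$. The partitions arising in this way are those of colour refinement, which ends after at most $n$ rounds.

We now prove the claim.

*Words.* Let $\kappa=|K|$. For $\lambda\in\Lambda$, put $f_0^\lambda=\mathbf 1$ and $f_a^\lambda=f_{\lambda^{-1}(a)}$ for $a\in[\kappa]$. Let $W_0$ consist of the empty word, and let $W_{j+1}=[r]\times\{0,\dots,\kappa\}\times W_j$. The empty word evaluates to $\mathbf 1$. Other words are evaluated by
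$$(i,a,w)(\lambda)=A_i\big(f_a^\lambda\odot w(\lambda)\big).$$
Let $U_j$ be the span of the vectors $w(\lambda)$, $w\in W_j$. It does not depend on $\lambda$, and it is $\mathcal W$-invariant for $j\ge1$.

Since the diagonal $A_i$ sum to the identity,
$$f_a^\lambda\odot w(\lambda)=\sum_{A_i\text{ diagonal}}(i,a,w)(\lambda).\tag{1}$$
Taking $a=0$ shows that $U_j\le U_{j+1}$. As $U_{j+1}$ is determined by $U_j$, the sequence is constant once two consecutive terms agree. Hence $U_{n-1}=U_n$.

*The invariant.* We construct labelling cosets $\Lambda=\Lambda_0\supseteq\dots\supseteq\Lambda_n$, with groups $\Gamma_j$, such that
$$w(\lambda)^Tw'(\lambda)\ \text{ is independent of }\lambda\in\Lambda_j,\quad\text{for all }w,w'\in W_j.\tag{2}$$
This holds for $j=0$.

Suppose it holds for $j$. A Gram matrix determines the linear relations among its vectors. Hence, for $\lambda,\lambda'\in\Lambda_j$, the assignment $w(\lambda)\mapsto w(\lambda')$ defines a linear automorphism $L_{\lambda\lambda'}$ of $U_j$. For $j\ge1$, it commutes with $\mathcal W$, because each product $A_hA_i$ is a fixed linear combination of $A_1,\dots,A_r$.

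Let $\widehat U_j$ be the space of formal combinations of words in $W_j$ modulo these common linear relations. A permutation $\gamma\in\Gamma_j$ acts on words by renaming labels and fixing $0$. We have $(\gamma w)(\lambda)=w(\gamma^{-1}\lambda)$, so $\Gamma_j$ acts on $\widehat U_j$. Evaluation at $\lambda$ identifies $\widehat U_j$ with $U_j$ and $\gamma$ with $L_{\lambda,\gamma^{-1}\lambda}$. By Lemma 2.1, this representation has width at most $\mu$. For $j=0$, it is trivial.

*The inductive step.* The $\Gamma_j$-module
$$Y=\mathbb Q^{r}\otimes\mathbb Q^{\{0,\dots,\kappa\}}\otimes\widehat U_j,$$
with trivial action on the first factor, has width at most $d\mu$. Each $\lambda\in\Lambda_j$ defines a linear map $Y\to\mathbb Q^V$ by evaluating the words $(i,a,w)$. Let $B_\lambda\in Y^*\otimes Y^*$ be the pullback of the standard inner product along this map. Then $B_{\gamma\lambda}=\gamma B_\lambda$ for $\gamma\in\Gamma_j$. So the forms $B_\lambda$ constitute one orbit in a representation of width at most $(d\mu)^2$.

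Apply Theorem 1.4 to obtain the representative $B^*$ of this orbit, and set
$$\Lambda_{j+1}=\{\lambda\in\Lambda_j\mid B_\lambda=B^*\}.$$
Every word in $W_{j+1}$ represents an element of $Y$. Hence (2) holds for $j+1$.

*Size and canonicity.* We maintain a basis of $\widehat U_j$ consisting of words. The basis of $\widehat U_{j+1}$ is chosen greedily, in lexicographic order, among the words $(i,a,w)$ with $w$ in the previous basis. This choice depends only on $B^*$.

Words in $W_j$ evaluate to integer vectors with entries at most $n^{2j}$. Each $\gamma\in\Gamma_j$ maps basis words to words. By Cramer's rule, its matrix on $\widehat U_j$ has entries of polynomial bit length, and the Gram determinant of the basis is a common denominator for all $\gamma$. In Theorem 1.4, we may thus take $\delta$ to be the square of this determinant and $b$ a fixed polynomial in $n$.

The group $\Gamma_j$, its matrices, the numbers $\delta$ and $b$, and the orbit are all expressed in terms of labels and colour indices. They coincide for isomorphic inputs. Hence $\Lambda_{j+1}$ is canonical.

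*Labelling the level sets.* Let $\lambda,\lambda'\in\Lambda_n$, and let $L=L_{\lambda\lambda'}$ be the associated automorphism of $U_n$. By (1) with $a=0$, we have $L(w(\lambda))=w(\lambda')$ for $w\in W_{n-1}$ as well. Using (1) again, together with $U_{n-1}=U_n$, we obtain
$$L\mathbf 1=\mathbf 1,\qquad L(f_a^\lambda\odot u)=f_a^{\lambda'}\odot Lu\quad\text{for all }u\in U_n\text{ and }a\in[\kappa].\tag{3}$$
The space $\mathbb Q^{\mathcal R}$ is the unital algebra generated by the $f_k$ under $\odot$. So it lies in $U_n$, and by (3), $L$ restricts to an algebra automorphism of it. Thus $L$ permutes the vectors $\mathbf 1_R$, $R\in\mathcal R$.

Each class $R$ has a tuple of values $(f_a^\lambda(R))_{a\in[\kappa]}$, and distinct classes have distinct tuples. By (3), $L$ maps the class with a given tuple under $\lambda$ to the class with the same tuple under $\lambda'$. In particular, the set of tuples is the same for all members of $\Lambda_n$, and $\Gamma_n$ permutes it.

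Let $\bar\lambda$ label the classes in the lexicographic order of their tuples. The labellings $\bar\lambda$, $\lambda\in\Lambda_n$, form a labelling coset. The permutation representation of its group is a subrepresentation of $\widehat U_n$, so it has width at most $\mu$.

Finally, $L$ carries the ordered basis given by $\bar\lambda$ to the one given by $\bar\lambda'$, and it commutes with $\mathcal W$. If $\mathcal R$ is equitable, the two labellings therefore give the same quotient matrices. This proves the claim. ∎

**Corollary 4.4.** *Given an unordered family of $s\le2\mu+1$ equitable partitions $\mathcal P_1,\dots,\mathcal P_s$ with charts, a chart of $\langle\mathcal P_1,\dots,\mathcal P_s\rangle$ can be computed by a fast canonical procedure.*

*Proof.* Let $K$ be the disjoint union of the partitions. Consider all labellings of $K$ obtained as follows. Sort the partitions by their quotient matrices, breaking ties in any way, and concatenate labellings from their charts.

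Let $\Lambda$ be the smallest labelling coset containing all of these. Fix one concatenation. The group of $\Lambda$ is generated by the groups of the charts, each acting on its own block of labels, and by the order-preserving swaps of blocks with equal quotient matrices. It commutes with the action of $\mathcal W$ on $\bigoplus_i\mathbb Q^{\mathcal P_i}$. By Lemma 2.1, $\Lambda$ has width at most $s\mu$. Apply Lemma 4.3 to the indicator vectors of the classes. ∎

### 4.3 Splitting Small Classes

For an integer $t$ and a fibre $\Delta$, form the undirected graph on $\Delta$ given by all matrices $A_i$ that are supported on $\Delta\times\Delta$ and have valency at most $t$. Call its connected components the *$t$-blocks* of $\Delta$. The next lemma follows from the standard bound of the average valency by the multiplicity.

**Lemma 4.5.** *Every fibre has at most $2\mu$ many $2\mu$-blocks.*

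*Proof.* Let $D_\Delta\in\mathcal W$ be the diagonal indicator matrix of the fibre $\Delta$. For an irreducible module $S$, let $d_S$ be the rank of $D_\Delta$ on $S$. The number of matrices $A_i$ supported on $\Delta\times\Delta$ is
$$\dim D_\Delta\mathcal WD_\Delta=\sum_Sd_S^2\ge\sum_Sd_S\ge|\Delta|/\mu.$$
Their valencies sum to $|\Delta|$, so at most $|\Delta|/(2\mu)$ of them have valency greater than $2\mu$. Hence at least $|\Delta|/(2\mu)$ have valency at most $2\mu$. These have disjoint supports and positive valencies. Every block therefore has at least $|\Delta|/(2\mu)$ vertices. ∎

From now on, let $t$ be the least positive integer such that every fibre has at most $t$ many $t$-blocks. It can be computed in polynomial time, and $t\le2\mu$. Call a set *small* if its size lies between $2$ and $t$.

**Lemma 4.6.** *Given an equitable partition $\mathcal P$ with a small class, and a chart of $\mathcal P$, a fast canonical procedure computes a strictly finer equitable partition and a chart of it.*

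*Proof.* For every small class $C\in\mathcal P$, let
$$\mathcal Q_C=\langle\mathcal P,\ \mathbf 1_{\{v\}}\ (v\in C)\rangle.$$
Label the disjoint union of $\mathcal P$ and $C$ by a labelling from the given chart, followed by an arbitrary labelling of $C$. This labelling coset has width at most $\max\{\mu,t\}$. Lemma 4.3 yields a chart of $\mathcal Q_C$.

There may be too many small classes to apply Corollary 4.4 to the $\mathcal Q_C$. We extract a smaller canonical family.

Let $\mathcal T$ be the algebra generated by $\mathcal W$ and the diagonal indicator matrices $D_C$ of all classes $C\in\mathcal P$. It is closed under transposition, hence semisimple. For small $C$, let $e_C$ be the identity element of the two-sided ideal $\mathcal TD_C\mathcal T$. It is a central idempotent of $\mathcal T$, namely the orthogonal projection onto the $\mathcal T$-module generated by the vectors $\mathbf 1_{\{v\}}$, $v\in C$.

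The space $\mathbb Q^{\mathcal Q_C}$ is a $\mathcal T$-module containing these vectors. Therefore
$$\operatorname{im}e_C\le\mathbb Q^{\mathcal Q_C}.\tag{4}$$

An *atom* is a non-zero product that contains, for each small class $C$, either the factor $e_C$ or the factor $1-e_C$, with at least one factor of the first kind. Atoms are mutually orthogonal projections, and each $e_C$ is a sum of atoms. There are at most $n$ atoms. They can be computed in polynomial time by multiplying in one factor at a time and discarding zero products.

Call an atom $e$ *useful* if $\operatorname{im}e\not\le\mathbb Q^{\mathcal P}$. A useful atom exists. Indeed, for $v$ in a small class $C$, the vector $\mathbf 1_{\{v\}}$ lies in $\operatorname{im}e_C$ but not in $\mathbb Q^{\mathcal P}$.

Let $\mathcal E$ be the set of those useful atoms whose tuple $(\operatorname{tr}(eA_i))_{i\in[r]}$ is lexicographically least. The images of the members of $\mathcal E$ are non-zero $\mathcal W$-modules with the same character, so they are isomorphic. Their sum in $\mathbb Q^V$ is direct. By the definition of $\mu$,
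$$1\le|\mathcal E|\le\mu.$$

For $e\in\mathcal E$, let $\mathcal P_e=\langle\mathcal P,\operatorname{im}e\rangle$. It is strictly finer than $\mathcal P$. There is at least one small class $C$ with $ee_C=e$. For each such class, (4) shows that $\mathcal Q_C$ refines $\mathcal P_e$. By Lemma 4.2, we can coarsen the charts of all these $\mathcal Q_C$ to charts of $\mathcal P_e$ and merge them.

Finally, Corollary 4.4 gives a chart of $\langle\mathcal P_e\mid e\in\mathcal E\rangle$. Every step was canonical. ∎

### 4.4 Proof of Theorem 1.2

Run 2-WL, and compute $t$ and the $t$-blocks.

*Charts for single vertices.* For every $x\in V$, Lemma 4.3 with $|K|=1$ gives a chart of $\langle\mathbf 1_{\{x\}}\rangle$. Apply Lemma 4.6 until no small class remains, which takes at most $n$ steps. We obtain an equitable partition $\mathcal P_x$ and a chart of it, both canonical for the pair $(G,x)$.

Every vertex of the $t$-block containing $x$ is a singleton class of $\mathcal P_x$. This is true of $x$ itself. Suppose that it is true of $v$, and let $A_i$ be supported on the square of the fibre of $v$ and have valency at most $t$. The support of $A_i\mathbf 1_{\{v\}}$ is a union of classes and has at most $t$ elements. Since there are no small classes, all these classes are singletons. The same applies to $A_i^T$, and the assertion follows by connectivity.

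*Charts for blocks.* For a $t$-block $B$, let $\mathcal P_B=\langle\mathbf 1_{\{v\}}\mid v\in B\rangle$. We have just seen that $\mathcal P_x$ refines $\mathcal P_B$ for every $x\in B$. Coarsen the charts of these $\mathcal P_x$ and merge the results. This gives a chart of $\mathcal P_B$ which is canonical for $(G,B)$.

*A chart for the graph.* Let $\Delta_1,\dots,\Delta_q$ be the fibres in their canonical order. Let $\mathcal S_0$ be the partition into fibres. It is equitable, and its canonical order is a chart with a single member. Define
$$\mathcal S_j=\langle\mathcal S_{j-1},\ \mathcal P_B\ (B\text{ a }t\text{-block of }\Delta_j)\rangle.$$
Each step combines at most $t+1\le2\mu+1$ partitions. Corollary 4.4 therefore gives canonical charts of $\mathcal S_1,\dots,\mathcal S_q$ in turn.

The partition $\mathcal S_q$ consists of singletons. Its chart is a labelling coset $\Lambda$ of $V$, all of whose members turn $A_1,\dots,A_r$ into the same matrices. Thus they turn $G$ into the same graph on $[n]$. Since $\Lambda$ is canonical, this graph is a canonical form of $G$.

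Any two members of $\Lambda$ differ by an automorphism of $G$. Conversely, canonicity implies that $\Lambda$ is invariant under $\operatorname{Aut}(G)$. Hence $\Lambda=\lambda\operatorname{Aut}(G)$ for any $\lambda\in\Lambda$, and generators of $\operatorname{Aut}(G)$ can be read off.

We have made polynomially many calls to fast procedures, each on an input of polynomial size. None of them requires the value of $\mu$. ∎

## 5 Conclusion

We have shown that a bound $m$ on the eigenvalue multiplicities reduces graph canonisation to polynomially many canonisations of strings, up to a factor quasipolynomial in $m$, where each string has length $2^{O(\log^3m)}$. The Weisfeiler–Leman algorithm supplies the algebra that controls all representations occurring along the way. Representation theory then reduces each of them to a small permutation domain.

Two questions remain open. First, our bound depends on the largest multiplicity. Can one eigenspace of arbitrary dimension be allowed? This would cover graphs of small rank, and it is closely related to congruence testing for point sets in $\mathbb R^m$. Second, Theorem 1.4 uses a given permutation representation of the group. It would be interesting to obtain the same deterministic bound for finite groups given only by rational matrices.
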